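\documentclass[11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\DeclareMathOperator{\Vol}{Vol}
\numberwithin{equation}{section}

\begin{document}

\title{Gaps between values of real forms of arbitrary degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the analogue in every degree of the Davenport--Lewis conjecture on quadratic forms. If a positive definite real form of degree $k$ is not proportional to a rational form, and if its singular locus has codimension greater than $k(k-1)2^k$, then the gaps between its values at integer points tend to zero. Under the same condition on the singular locus, we obtain the optimal remainder in the associated lattice point problem, and a quantitative Oppenheim theorem for indefinite forms. No diagonal structure, genericity or Diophantine condition is assumed. The main ingredient is a uniform sublevel set estimate for polynomial maps, proved with interpolation determinants.
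\end{abstract}

\maketitle

\section{Introduction}

The values of an irrational quadratic form at integer points are well distributed once there are enough variables. For indefinite forms this is Oppenheim's conjecture, proved by Margulis~\cite{Ma}. For positive definite forms it is the conjecture of Davenport and Lewis~\cite{DL} that consecutive values become arbitrarily close, proved by Bentkus and G\"otze~\cite{BG99,Go}. In higher degree, Birch's theorem~\cite{Bi} describes the values of any \emph{integral} form with a small singular locus. This article provides its counterpart for \emph{real} coefficients. We begin with some terminology.

\begin{defi}
Let $P\in\R[x_1,\dots,x_n]$ have degree $k\geq2$, and let $F$ be its homogeneous part of degree $k$.
\begin{itemize}
\item The \emph{rank} $r(F)$ is the codimension in $\C^n$ of $\{\nabla F=0\}$.
\item $P$ is \emph{irrational} if $P-P(0)$ is not a real multiple of a polynomial with integer coefficients.
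\item $P$ is \emph{Diophantine} if the ratio $\xi$ of some two coefficients of $F$ satisfies $\operatorname{dist}(m\xi,\Z)\geq cm^{-A}$ for all integers $m\geq1$, with constants $c,A>0$.
\end{itemize}
\end{defi}

Our standing hypothesis is
\begin{equation}\label{e:rank}
\boxed{r(F)>k(k-1)2^k.}
\end{equation}
It holds for every nonsingular form in more than $k(k-1)2^k$ variables.

\subsection{Positive definite forms}
Our first result settles the Davenport--Lewis problem in every degree, for forms of large rank.

\begin{theo}[Gaps]\label{t:gaps}
Suppose that $F$ is positive definite and satisfies~\eqref{e:rank}, and that $P$ is irrational. Then, for every $h>0$,
$$\#\{x\in\Z^n:\ s<P(x)\leq s+h\}\sim h\,\frac nk\Vol\{F\leq1\}\,s^{\frac nk-1},\qquad s\to+\infty.$$
In particular, the gaps between consecutive elements of $P(\Z^n)$ tend to zero. If $P$ is Diophantine, the gap following the value $s$ is $O(s^{-\delta})$ for some $\delta>0$.
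\end{theo}

\begin{rema}
Some condition like~\eqref{e:rank} is necessary. The quartic form
$$(x_1^2+\dots+x_m^2)^2+\sqrt2\,(x_{m+1}^2+\dots+x_n^2)^2,\qquad 1\leq m<n,$$
is irrational and positive definite, and it has no real critical point other than $0$. It takes only $O(s)$ distinct values below $s$ on $\Z^n$, so its gaps do not tend to zero, however large $n$ is.
\end{rema}

The second result concerns the counting function of the values. Up to normalization, this is the eigenvalue counting function of the elliptic operator $P(D)$ on the flat torus.

\begin{theo}[Lattice point remainder]\label{t:remainder}
Suppose that $F$ is positive definite and satisfies~\eqref{e:rank}. Then
$$\#\{x\in\Z^n:\ P(x)\leq s\}=\Vol\{P\leq s\}+O\big(s^{\frac nk-1}\big),\qquad s\to+\infty.$$
The remainder is $o(s^{\frac nk-1})$ if and only if $P$ is irrational. If $P$ is Diophantine, it is $O(s^{\frac nk-1-\delta})$ for some $\delta>0$.
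\end{theo}

The set $\{P\leq s\}$ need not be convex, and nothing is assumed about the curvature of its boundary.

\subsection{Indefinite forms}
When $F$ changes sign, we obtain a quantitative Oppenheim theorem.

\begin{theo}[Oppenheim type theorem]\label{t:oppenheim}
Suppose that $F$ takes both signs and satisfies~\eqref{e:rank}, and that $P$ is irrational. Then $P(\Z^n)$ is dense in $\R$. More precisely, let $w\in C_c^\infty(\R^n)$ be nonnegative with $w(0)>0$. There is $c_w>0$ such that, for all $a<b$,
$$\sum_{x\in\Z^n:\ a<P(x)\leq b}w(x/N)\sim c_w(b-a)N^{n-k},\qquad N\to+\infty.$$
\end{theo}

\subsection{Related results}

\subsubsection{Quadratic forms}
For $k=2$, condition~\eqref{e:rank} reads $r(F)\geq9$, which is the range of Bentkus and G\"otze~\cite{BG97,BG99}. G\"otze~\cite{Go} reached five variables, and~\cite{Ma,EMM} need fewer variables still in the indefinite case. We claim nothing new in degree two. From~\cite{BG97,BG99} we take two ideas. The first is that large values of an exponential sum repel each other. The second is that, once this is known, a qualitative bound on the sum is enough to exploit irrationality.

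\subsubsection{Special forms of higher degree}
Bentkus and G\"otze~\cite{BG01} treated polynomials whose leading form is diagonal. Freeman~\cite{Fr} adapted their ideas to the Davenport--Heilbronn method for diagonal inequalities. Chow~\cite{Ch} treated real shifts of integral forms. For arbitrary real forms of odd degree in sufficiently many variables, Schmidt~\cite{Sc} proved that $|F(x)|<\varepsilon$ has a nonzero integer solution. That theorem gives neither density of the values nor an asymptotic formula.

\subsubsection{The repulsion principle in higher degree}
The closest work is that of Rydin Myerson. Building on~\cite{BG97} and on M\"uller~\cite{Mu}, he showed in~\cite{RM1} that repulsion holds in any degree, provided one can bound the number of solutions of an auxiliary multilinear inequality. He proved such a bound for cubic forms~\cite{RM2} and, in higher degree, for forms in a Zariski open set~\cite{RM3}. He has also discussed real coefficients~\cite{RM4}. In these cases his bound is numerically stronger than ours.

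Section~\ref{s:sums} below follows his reduction, with smooth weights so that no factor $N^\varepsilon$ is lost. Our contribution is an auxiliary bound for \emph{every} form, with an exponent depending only on the degree and the rank. To our knowledge, for $k\geq4$ the three theorems above were not known for all nonsingular forms, in any number of variables.

\section{Analytical results: a counting estimate and a sublevel set estimate}

\subsection{The weighted counting function}
Fix a nonnegative $w\in C_c^\infty(\R^n)$, not identically zero. For real $N\geq1$, set
$$\Delta_N(s):=\sum_{x\in\Z^n:\ P(x)\leq s}w(x/N)-\int_{\{P\leq s\}}w(x/N)\,dx.$$
The results of the introduction all follow from the next statement.

\begin{theo}\label{t:weighted}
Assume~\eqref{e:rank}. As $N\to\infty$, the quantity $\sup_{s\in\R}|\Delta_N(s)|$ is
\begin{enumerate}
\item $O(N^{n-k})$ in all cases;
\item $o(N^{n-k})$ if $P$ is irrational;
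\item $O(N^{n-k-\delta})$ for some $\delta>0$ if $P$ is Diophantine.
\end{enumerate}
\end{theo}

\subsection{The auxiliary inequality}
Weyl differencing leads to the multilinear map
$$\Gamma(h):=\nabla\,\partial_{h_1}\cdots\partial_{h_{k-1}}F\in\R^n,\qquad h=(h_1,\dots,h_{k-1})\in(\R^n)^{k-1}.$$
If $F$ is integral, a small value of $\Gamma$ at an integer point must be zero, and Birch concludes by counting points on a variety. For real $F$ one has to bound the size of the set where $\Gamma$ is merely small. This is done by the following theorem.

\begin{theo}\label{t:sublevel}
Let $F\neq0$ be a real form of degree $k\geq2$, and let $0<\theta<r(F)/(k-1)$. There is $C>0$ such that, for all $\eta>0$,
$$\Vol\big\{h\in[-2,2]^{(k-1)n}:\ |\Gamma(h)|\leq\eta\big\}\leq C\eta^\theta.$$
\end{theo}

An exponent of the form codimension divided by degree is familiar from lower bounds for log canonical thresholds~\cite{dFEM}. Our proof is elementary. It bounds an interpolation determinant from above and from below, in the manner of Bombieri and Pila~\cite{BP}. The upper bound is a finite form of the relation between polynomial maps and transfinite diameter studied by DeMarco and Rumely~\cite{DR}.

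\subsection{Organization of the article}
Section~\ref{s:background} lists the classical results that we use. Theorem~\ref{t:sublevel} is proved in Section~\ref{s:sublevel}, and it is applied to exponential sums in Section~\ref{s:sums}. Section~\ref{s:weighted} proves Theorem~\ref{t:weighted}, and Section~\ref{s:end} deduces the theorems of the introduction.

\subsection{Comments on the hypothesis}
The bound in~\eqref{e:rank} is $k$ times Birch's bound $(k-1)2^k$ for integral forms. We do not expect it to be optimal, and we do not determine the least admissible rank.

\section{Background}\label{s:background}

We write $e(t)=e^{2\pi it}$. For a vector $v$, we denote by $|v|$ its supremum norm and by $\|v\|$ its distance to the integer lattice. The notation $X\lesssim Y$ means $X\leq CY$. In Sections~\ref{s:sums}--\ref{s:end}, the constant may depend on $P$, $w$ and the fixed exponents, but never on $N$ or on a frequency. We use four classical facts.

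\smallskip
\noindent\textbf{(A) Free modules}~\cite[\S2.3]{St}.
Let $G_1^0,\dots,G_r^0\in\R[x_1,\dots,x_r]$ be forms of positive degree with no common zero in $\C^r\setminus\{0\}$. They are algebraically independent, and $\R[x_1,\dots,x_r]$ is a free module over $\R[G_1^0,\dots,G_r^0]$ with a finite homogeneous basis.

\smallskip
\noindent\textbf{(B) Davenport's shrinking lemma}~\cite[Lemma~12.6]{Da}.
Let $M$ be a real symmetric $n\times n$ matrix. Let $H\geq2$, $0<\delta\leq1/H$ and $0<\vartheta\leq1$. Then, with a constant depending only on $n$,
$$\#\{u\in\Z^n:|u|<H,\ \|Mu\|<\delta\}\lesssim\vartheta^{-n}\,\#\{u\in\Z^n:|u|<\vartheta H,\ \|Mu\|<\vartheta\delta\}.$$

\smallskip
\noindent\textbf{(C) Weyl's theorem}~\cite{We}.
Suppose that a real polynomial $Q$ has an irrational coefficient other than its constant term. Then $N^{-n}\sum_{x\in\Z^n}W(x/N)e(Q(x))\to0$ for every continuous compactly supported $W$.

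\smallskip
\noindent\textbf{(D) Esseen's inequality}~\cite[Chapter~V]{Pe}.
Let $\mu,\mu'$ be finite positive measures on $\R$ of equal mass, and suppose that $\mu'$ has a continuous density bounded by $M$. Then, for all $T>0$ and with an absolute constant,
$$\sup_s\big|(\mu-\mu')((-\infty,s])\big|\lesssim\int_{-T}^T|\widehat\mu(\alpha)-\widehat{\mu'}(\alpha)|\frac{d\alpha}{|\alpha|}+\frac MT.$$

\section{Sublevel sets of polynomial maps}\label{s:sublevel}

Fix integers $r,D\geq1$. Let $\mathcal P_D$ be the space of real polynomials of degree at most $D$ in $r$ variables, and let $L=\dim\mathcal P_D$. We index its monomials $x^\mu$ by the set $\mathcal I$ of multi-indices with $\mu_1+\dots+\mu_r\leq D$. The sum of their degrees is
$$\Sigma:=\sum_{\mu\in\mathcal I}(\mu_1+\dots+\mu_r)=\frac r{r+1}DL\geq\frac{DL}2.$$
By symmetry, $\sum_{\mu\in\mathcal I}\mu_j=\Sigma/r$ for each $j$.

\subsection{A lower bound for interpolation determinants}

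\begin{lemm}\label{l:vandermonde}
Let $K\subset[-1,1]^r$ be a Borel set of measure $v>0$, and let $\varepsilon>0$. There are points $p_i\in K$, $i\in\mathcal I$, such that
$$\big|\det(p_i^\mu)_{i,\mu\in\mathcal I}\big|\gtrsim v^{(1+\varepsilon)\Sigma/r},$$
with a constant depending only on $r$, $D$ and $\varepsilon$.
\end{lemm}

\begin{proof}
We first construct sets $K_j\subset[-1,1]^j$, of measure $v_j$, and widths $\ell_j\in(0,2]$. Fix a small $\varepsilon'>0$ and start from $K_r=K$. Given $K_j$ with $j\geq2$, let $f(x')$ be the length of its fibre over $x'\in[-1,1]^{j-1}$. Put $A=\sup_{\ell>0}\ell\Vol\{f\geq\ell\}$. Then
$$v_j=\int_0^2\Vol\{f\geq\ell\}\,d\ell\leq\int_0^2\min(2^{j-1},A/\ell)\,d\ell\lesssim A^{1/(1+\varepsilon')}.$$
So we can choose $\ell_j$ such that $K_{j-1}:=\{f\geq\ell_j\}$ satisfies $\ell_jv_{j-1}\gtrsim v_j^{1+\varepsilon'}$. At the last step, set $\ell_1=v_1$. Since $\ell_j\leq2$, all the $v_j$ are $\gtrsim v^{(1+\varepsilon')^r}$. Multiplying the inequalities gives, for $\varepsilon'$ small enough,
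\begin{equation}\label{e:widths}
\ell_1\cdots\ell_r\gtrsim v^{1+\varepsilon}.
\end{equation}

A subset of $\R$ of measure at least $\ell$ contains $D+1$ points at mutual distances at least $\ell/(2D+2)$. Choose such points $t_0,\dots,t_D$ in $K_1$. For each $i_1$, choose such points $t_{i_10},\dots,t_{i_1D}$ in the fibre of $K_2$ over $t_{i_1}$, and continue in the same way. For $i\in\mathcal I$, define
$$p_i:=(t_{i_1},t_{i_1i_2},\dots,t_{i_1\dots i_r})\in K,\qquad Q_i(x):=\prod_{j=1}^r\ \prod_{0\leq l<i_j}\big(x_j-t_{i_1\dots i_{j-1}l}\big).$$
The polynomial $Q_i$ equals $x^i$ plus terms of lower degree. Hence the determinant in the statement equals $\det(Q_i(p_{i'}))$.

Suppose that $i'$ precedes $i$ in the lexicographic order, and let $j$ be the first place where they differ. The factor of $Q_i$ with indices $j$ and $l=i'_j$ vanishes at $p_{i'}$. The matrix $(Q_i(p_{i'}))$ is therefore triangular. Its diagonal entries satisfy $|Q_i(p_i)|\gtrsim\prod_j\ell_j^{i_j}$. So its determinant has modulus $\gtrsim(\ell_1\cdots\ell_r)^{\Sigma/r}$, and~\eqref{e:widths} concludes the proof.
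\end{proof}

\subsection{Maps with nondegenerate leading part}

\begin{prop}\label{p:maps}
Let $G_1^0,\dots,G_r^0$ be real forms of degree $d\geq1$ in $r$ variables, with no common zero in $\C^r\setminus\{0\}$. Let $0<\theta<r/d$. There is $C>0$ such that, for all real polynomials $G_j$ with $\deg(G_j-G_j^0)<d$ and all $\eta>0$,
$$\Vol\{x\in[-1,1]^r:\ |G_1(x)|,\dots,|G_r(x)|\leq\eta\}\leq C\eta^\theta.$$
\end{prop}

The constant $C$ does not depend on the lower order terms of the $G_j$.

\begin{proof}
Let $K$ be the set in the statement and $v$ its measure. We may assume $v>0$ and $\eta\leq1$. Let $e_1,\dots,e_m$ be the homogeneous basis given by (A), and let $D_0$ be the largest of its degrees. For a multi-index $\nu$, write $\bar\nu=\nu_1+\dots+\nu_r$. The homogeneous polynomials
$$(G^0)^\nu e_l,\qquad d\bar\nu+\deg e_l\leq D,$$
form a basis of $\mathcal P_D$. Their degrees therefore add up to $\Sigma$, so that
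$$\sum_{(\nu,l)}\bar\nu\geq\frac{\Sigma-D_0L}{d}\geq\frac\Sigma d\Big(1-\frac{2D_0}D\Big).$$
Each $G^\nu e_l$ differs from $(G^0)^\nu e_l$ by terms of lower degree. Thus the $G^\nu e_l$ also form a basis of $\mathcal P_D$, and the change of basis between the two has determinant $1$. Consequently there is $c>0$, depending only on $G^0$, the $e_l$ and $D$, such that for any points $p_i\in K$,
$$|\det(p_i^\mu)|=c\,\big|\det\big((G^\nu e_l)(p_i)\big)\big|\lesssim\eta^{\frac\Sigma d(1-\frac{2D_0}D)}.$$
The inequality holds because the column indexed by $(\nu,l)$ has entries $O(\eta^{\bar\nu})$. With the points of Lemma~\ref{l:vandermonde}, we obtain
$$v^{1+\varepsilon}\lesssim\eta^{\frac rd(1-\frac{2D_0}D)}.$$
It remains to take $D$ large and $\varepsilon$ small.
\end{proof}

\subsection{Proof of Theorem~\ref{t:sublevel}}
Put $r=r(F)$. The cone $\{\nabla F=0\}\subset\C^n$ has dimension $n-r$. A generic linear map $\iota:\C^r\to\C^n$ therefore satisfies $\nabla F(\iota x)\neq0$ for all $x\neq0$. The map $x\mapsto\nabla F(\iota x)$ then defines a morphism $\mathbb P^{r-1}\to\mathbb P^{n-1}$, whose image has dimension at most $r-1$. So a generic linear map $\pi:\C^n\to\C^r$ satisfies $\pi\nabla F(\iota x)\neq0$ for all $x\neq0$. Real matrices are Zariski dense, so we may take $\iota$ and $\pi$ real.

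For $a\in(\R^n)^{k-1}$, multilinearity gives
$$\pi\Gamma(a_1+\iota x,\dots,a_{k-1}+\iota x)=(k-1)!\,\pi\nabla F(\iota x)+(\text{terms of degree}<k-1\text{ in }x).$$
Apply Proposition~\ref{p:maps} with $d=k-1$. Uniformly in $a$, the set of $x\in[-1,1]^r$ such that
$$|\Gamma(a_1+\iota x,\dots,a_{k-1}+\iota x)|\leq\eta$$
has measure $O(\eta^\theta)$. Now integrate over $a$ in a cube containing all the translates of $[-2,2]^{(k-1)n}$ by the vectors $-(\iota x,\dots,\iota x)$, $x\in[-1,1]^r$. The theorem follows from Fubini's theorem.\qed

\section{Exponential sums}\label{s:sums}

From now on we assume~\eqref{e:rank}. This allows us to fix $\kappa$ with
\begin{equation}\label{e:kappa}
2k<\kappa<\frac{r(F)}{(k-1)2^{k-1}}.
\end{equation}

\subsection{Weyl differencing}
In this subsection we consider sums
$$U:=N^{-n}\sum_{x\in\Z^n}W(x/N)\,e(Q(x)).$$
Here $Q$ is any real polynomial of degree $k$ with leading form $\beta F$, where $\beta\neq0$. The weight $W$ is smooth and supported in a fixed cube, with fixed bounds on its derivatives. All estimates are uniform in $W$, in $\beta$ and in the lower order terms of $Q$.

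\begin{lemm}\label{l:weyl}
For $1\leq B\leq N$, one has $|U|^{2^{k-1}}\lesssim B^{-(k-1)n}\,\#\mathcal H$, where
$$\mathcal H:=\big\{h\in\Z^{(k-1)n}:\ |h|<B,\ \|\beta\Gamma(h)\|<B^{k-1}N^{-k}\big\}.$$
\end{lemm}

\begin{proof}
Let $H$ be an integer comparable to $N$ and larger than a sufficiently large multiple of $N$. Applying the Cauchy--Schwarz inequality $k-1$ times gives
$$|U|^{2^{k-1}}\lesssim N^{-kn}\sum_{|h|<H/2}\Big|\sum_{x\in\Z^n}W_h(x/N)\,e(\beta\Gamma(h)\cdot x)\Big|.$$
Each $W_h$ is a product of $2^{k-1}$ translates of $W$ or $\overline W$, so these weights are uniformly smooth. By Poisson summation, the inner sum is $O\big(N^n(1+H\|\beta\Gamma(h)\|)^{-n-1}\big)$.

Fix $h_2,\dots,h_{k-1}$, and divide $\R^n/\Z^n$ into half-open cubes of side $1/H$. Since $\Gamma$ is linear in $h_1$, taking differences shows that the number of $|h_1|<H/2$ with $\beta\Gamma(h)$ in a given cube is at most
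$$\#\{|h_1|<H:\ \|\beta\Gamma(h)\|<1/H\}.$$
As $\sum_{j\in\Z^n}(1+|j|)^{-n-1}<\infty$, summing over the cubes yields
$$|U|^{2^{k-1}}\lesssim H^{-(k-1)n}\,\#\{|h|<H:\ \|\beta\Gamma(h)\|<1/H\}.$$
In each variable $h_j$, the map $\beta\Gamma$ is given by a symmetric matrix. We apply (B) with $\vartheta=B/H$ to $h_1,\dots,h_{k-1}$ in turn. This replaces the conditions by $|h|<B$ and $\|\beta\Gamma(h)\|<B^{k-1}H^{-k}$, at the cost of a factor $(H/B)^{(k-1)n}$. Since $H\geq N$, the lemma follows.
\end{proof}

\begin{prop}\label{p:small}
One has $|U|\lesssim\eta(\beta)^\kappa$, where
$$\eta(\beta):=\frac1{N^k|\beta|}+|\beta|^{\frac1{k-1}}.$$
\end{prop}

\begin{proof}
Take $B=\min(N,c|\beta|^{-1/(k-1)})$, with $c>0$ so small that $|\beta\Gamma(h)|<1/2$ whenever $|h|<B$. If $B<1$, the claim is trivial. Otherwise, the nearest integer point to $\beta\Gamma(h)$ is $0$. So every $h\in\mathcal H$ satisfies
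$$|\Gamma(h/B)|<\frac1{N^k|\beta|}.$$
Considering separately the cases $|\beta|\leq N^{1-k}$ and $|\beta|\geq N^{1-k}$, we see that $\eta(\beta)\geq1/N$. Hence $1/B\lesssim\eta(\beta)$. Since $\Gamma$ is Lipschitz on bounded sets, $|\Gamma|\lesssim\eta(\beta)$ on the cube of side $1/B$ centred at $h/B$.

These cubes have disjoint interiors and lie in $[-2,2]^{(k-1)n}$. By~\eqref{e:kappa}, Theorem~\ref{t:sublevel} applies with $\theta=2^{k-1}\kappa$. It gives $B^{-(k-1)n}\#\mathcal H\lesssim\eta(\beta)^\theta$, and Lemma~\ref{l:weyl} concludes the proof.
\end{proof}

\subsection{Repulsion and mean values}
We now introduce
$$S(\alpha):=N^{-n}\sum_{x\in\Z^n}w(x/N)e(\alpha P(x)),\qquad I(\alpha):=\int_{\R^n}w(y)e(\alpha P(Ny))\,dy.$$

\begin{coro}\label{c:repulsion}
For $\alpha\in\R$ and $\beta\neq0$, one has
\begin{equation}\label{e:bounds}
|S(\beta)|\lesssim\eta(\beta)^\kappa,\qquad|S(\alpha+\beta)S(\alpha)|\lesssim\eta(\beta)^\kappa,\qquad|I(\alpha)|\lesssim(1+N^k|\alpha|)^{-\kappa}.
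\end{equation}
\end{coro}

\begin{proof}
The first bound is a case of Proposition~\ref{p:small}. For the second, write
$$S(\alpha+\beta)\overline{S(\alpha)}=N^{-2n}\sum_{z\in\Z^n}\sum_{x\in\Z^n}w\Big(\frac{x+z}N\Big)w\Big(\frac xN\Big)e\big((\alpha+\beta)P(x+z)-\alpha P(x)\big).$$
Only $O(N^n)$ values of $z$ contribute. For each of them, the phase is a polynomial in $x$ with leading form $\beta F$, so Proposition~\ref{p:small} applies.

For the third bound, let $\alpha\neq0$ and apply Proposition~\ref{p:small} at a scale $N'$ to the polynomial $\alpha P(Nx/N')$. Its leading form is $\alpha(N/N')^kF$. As $N'\to\infty$, the sum tends to $I(\alpha)$ and the bound tends to $(N^k|\alpha|)^{-\kappa}$. Finally, $I$ is bounded.
\end{proof}

\begin{lemm}\label{l:mean}
Let $J$ be a bounded interval, and suppose that $|S|\leq\Lambda$ on $J$. Then
$$\int_J|S(\alpha)|\,d\alpha\lesssim N^{-k}\Big(\Lambda^{1-\frac2\kappa}+|J|\,\Lambda^{1-\frac{2k}\kappa}\Big).$$
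\end{lemm}

\begin{proof}
Suppose that $|S|\geq\lambda$ at two distinct points $\alpha,\alpha'$. By~\eqref{e:bounds}, $\eta(\alpha-\alpha')\gtrsim\lambda^{2/\kappa}$. Hence
$$|\alpha-\alpha'|\leq CN^{-k}\lambda^{-2/\kappa}\qquad\text{or}\qquad|\alpha-\alpha'|\geq c\lambda^{2(k-1)/\kappa}.$$
Cover $J$ by intervals of length $\frac c2\lambda^{2(k-1)/\kappa}$. In each of them, the set $\{|S|\geq\lambda\}$ has diameter at most $CN^{-k}\lambda^{-2/\kappa}$. Therefore
$$\Vol\{\alpha\in J:\ |S(\alpha)|\geq\lambda\}\lesssim N^{-k}\big(\lambda^{-2/\kappa}+|J|\lambda^{-2k/\kappa}\big).$$
Since $\kappa>2k$, we may integrate this bound over $0<\lambda\leq\Lambda$.
\end{proof}

\subsection{The role of irrationality}
Write $F=\sum_\mu c_\mu x^\mu$, and put $C_0=(k-1)n^{k-1}$.

\begin{lemm}\label{l:approx}
There is $C_1>0$ with the following property. Let $1\leq B\leq N$ and $\alpha\neq0$, and suppose that $|S(\alpha)|^{2^{k-1}}\geq C_1/B$. Then there is an integer $1\leq q\lesssim B^{C_0}$ such that
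$$\|q\alpha c_\mu\|\lesssim B^{C_0}N^{-k}\qquad\text{for all }\mu.$$
\end{lemm}

\begin{proof}
A nonzero multilinear form vanishes at $O(B^{(k-1)n-1})$ integer points $|h|<B$, with a constant depending only on $n$ and $k$. Apply Lemma~\ref{l:weyl} with $\beta=\alpha$. If $C_1$ is large, no nonzero multilinear form can vanish on all of $\mathcal H$. So $\mathcal H$ contains $n^{k-1}$ elements whose tensors $h_1\otimes\dots\otimes h_{k-1}$ form a basis of $(\R^n)^{\otimes(k-1)}$.

These tensors have integer coordinates bounded by $B^{k-1}$. Their determinant $q_0$ is thus a nonzero integer of size $O(B^{C_0})$. By Cramer's rule, $q_0$ times any standard basis tensor is an integer combination of them, with coefficients $O(B^{C_0-(k-1)})$. The values of the components of $\Gamma$ on the standard basis tensors are the numbers $\mu!\,c_\mu$. By the definition of $\mathcal H$, we get $\|q_0\alpha\,\mu!\,c_\mu\|\lesssim B^{C_0}N^{-k}$. Since $\mu!$ divides $k!$, we can take $q=k!\,|q_0|$.
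\end{proof}

For $0<a\leq1\leq T$, set
$$\Lambda_N(a,T):=\sup_{a\leq|\alpha|\leq T}|S(\alpha)|.$$

\begin{lemm}\label{l:sup}
If $P$ is irrational, then $\Lambda_N(a,T)\to0$ as $N\to\infty$, for fixed $a$ and $T$. If $P$ is Diophantine, there is $\tau>0$ such that $\Lambda_N(N^{-\tau},N^\tau)\lesssim N^{-\tau/2^{k-1}}$.
\end{lemm}

\begin{proof}
Suppose that $|S(\alpha_N)|\geq\delta>0$ along a sequence $N\to\infty$, with $a\leq|\alpha_N|\leq T$. Apply Lemma~\ref{l:approx} with a large fixed $B$, and choose $\mu$ with $c_\mu\neq0$. After passing to a subsequence, $q$ and the nearest integer to $q\alpha_Nc_\mu$ are constant. Thus $\alpha_N=\alpha_0+O(N^{-k})$ for some fixed $\alpha_0\neq0$.

Along a further subsequence, the functions $w(y)e((\alpha_N-\alpha_0)P(Ny))$ converge uniformly to a continuous function $W$. Then
$$S(\alpha_N)=N^{-n}\sum_{x\in\Z^n}W(x/N)e(\alpha_0P(x))+o(1).$$
If $P$ is irrational, $\alpha_0P$ has an irrational nonconstant coefficient. By (C), $S(\alpha_N)\to0$, which is a contradiction.

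Now let $\xi=c_\mu/c_{\mu'}$ satisfy the Diophantine condition. Take $\tau>0$ small, $B=N^\tau$ and $N^{-\tau}\leq|\alpha|\leq N^\tau$. Suppose that $|S(\alpha)|^{2^{k-1}}\geq C_1/B$. Lemma~\ref{l:approx} gives $q\lesssim N^{C_0\tau}$ such that $q\alpha c_\mu$ and $q\alpha c_{\mu'}$ are within $O(N^{-1})$ of integers. Let $m$ be the nearest integer to $q\alpha c_{\mu'}$. For large $N$ we have
$$0<|m|\lesssim N^{(C_0+1)\tau}\qquad\text{and}\qquad\|m\xi\|\lesssim N^{-1}.$$
This is impossible for large $N$ once $A(C_0+1)\tau<1$.
\end{proof}

\section{Proof of Theorem~\ref{t:weighted}}\label{s:weighted}

Let $\mu_N$ and $\mu'_N$ be the images under $P$ of the measures
$$N^{-n}\sum_{x\in\Z^n}w(x/N)\delta_x\qquad\text{and}\qquad N^{-n}w(x/N)\,dx.$$
Their Fourier transforms are $S$ and $I$. By~\eqref{e:bounds}, $\mu'_N$ has a continuous density bounded by $\int|I|\lesssim N^{-k}$. Put $\sigma=1-2k/\kappa>0$. We claim that, for all $0<a\leq1\leq T$ and all large $N$,
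\begin{equation}\label{e:master}
N^{k-n}\sup_s|\Delta_N(s)|\lesssim\frac1N+a^\sigma+\frac Ta\,\Lambda_N(a,T)^\sigma+\frac1T,
\end{equation}
with a constant independent of $a$ and $T$. We split the integral in (D) into three ranges.

\smallskip
\noindent\emph{Small frequencies.}
Let $|\alpha|\leq\alpha_*:=c_*N^{1-k}$, where $c_*>0$ is a small constant. Poisson summation gives
$$S(\alpha)=\sum_{m\in\Z^n}\int w(y)\,e\big(\alpha P(Ny)-Nm\cdot y\big)\,dy.$$
On the support of $w$, all derivatives of $\alpha P(Ny)/N$ are $O(c_*)$. So for $m\neq0$ the phase has no stationary point. Repeated integration by parts shows that $S(\alpha)-I(\alpha)=O(N^{-A})$ for every $A$.

In particular, $\lambda_N:=S(0)/I(0)=1+O(N^{-A})$. We apply (D) to $\mu_N$ and $\lambda_N\mu'_N$, which have the same mass. This normalization changes $\Delta_N$ by $O(N^{n-A})$. The function $S-\lambda_NI$ vanishes at $0$ and has derivative $O(N^k)$. Hence, taking $A$ large,
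$$\int_{|\alpha|\leq\alpha_*}|S-\lambda_NI|\frac{d\alpha}{|\alpha|}\lesssim\int_0^1\min\Big(N^k,\frac{N^{-A}}\alpha\Big)d\alpha\lesssim N^{-k-1}.$$
By~\eqref{e:bounds}, the remaining contribution of $I$ is
$$\int_{|\alpha|\geq\alpha_*}|I|\frac{d\alpha}{|\alpha|}\lesssim N^{-\kappa}\leq N^{-k-1}.$$
It remains to estimate the contribution of $S$ on $\alpha_*\leq|\alpha|\leq T$.

\smallskip
\noindent\emph{Intermediate frequencies.}
Let $\alpha_*\leq t\leq a$. For $t\leq|\alpha|\leq2t$ we have $\eta(\alpha)\lesssim t^{1/(k-1)}$, and so $|S(\alpha)|\lesssim t^{\kappa/(k-1)}$. Lemma~\ref{l:mean} gives
$$\int_{t\leq|\alpha|\leq2t}|S|\frac{d\alpha}{|\alpha|}\lesssim N^{-k}\Big(t^{\frac{\kappa-k-1}{k-1}}+t^{\frac{\kappa-2k}{k-1}}\Big)\lesssim N^{-k}t^\sigma.$$
Summing over dyadic $t$, the range $\alpha_*\leq|\alpha|\leq a$ contributes $O(N^{-k}a^\sigma)$.

\smallskip
\noindent\emph{Large frequencies.}
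Since $\Lambda_N(a,T)\lesssim1$, Lemma~\ref{l:mean} also gives
$$\int_{a\leq|\alpha|\leq T}|S|\frac{d\alpha}{|\alpha|}\lesssim N^{-k}\,\frac Ta\,\Lambda_N(a,T)^\sigma.$$

\smallskip
The last term in (D) is $O(N^{-k}/T)$, so~\eqref{e:master} is proved. Taking $a=T=1$ gives assertion~(1). If $P$ is irrational, we let $N\to\infty$ in~\eqref{e:master} and use Lemma~\ref{l:sup}. We then let $a\to0$ and $T\to\infty$, which gives~(2). If $P$ is Diophantine, we take $T=1/a=N^\delta$ with $\delta=\sigma\tau/(3\cdot2^{k-1})$. Every term on the right of~\eqref{e:master} is then bounded by a negative power of $N$, which gives~(3).\qed

\section{Proofs of Theorems~\ref{t:gaps}, \ref{t:remainder} and~\ref{t:oppenheim}}\label{s:end}

\subsection{The main term}
As $N\to\infty$, the function $\gamma\mapsto I(N^{-k}\gamma)$ converges pointwise to $\int w(y)e(\gamma F(y))\,dy$. By~\eqref{e:bounds}, it is dominated by a multiple of $(1+|\gamma|)^{-\kappa}$. Fourier inversion then shows that the image of $w(y)\,dy$ under $F$ has a continuous density $\rho_w$. It also shows that the density of $\mu'_N$ at $s$ is $N^{-k}(\rho_w(N^{-k}s)+o(1))$, uniformly in $s$. Hence, uniformly for $s\in\R$ and for $h>0$ bounded,
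\begin{equation}\label{e:main}
\int_{\{s<P\leq s+h\}}w(x/N)\,dx=hN^{n-k}\big(\rho_w(N^{-k}s)+o(1)\big).
\end{equation}

\subsection{Positive definite forms}
Choose $w$ equal to $1$ on $\{F\leq2\}$, and take $N=s^{1/k}$. For $h$ bounded and $s$ large, $w(x/N)=1$ whenever $P(x)\leq s+h$. So $\Delta_N(s)$ is the remainder in Theorem~\ref{t:remainder}, and the three upper bounds in that theorem follow from Theorem~\ref{t:weighted}.

For $0\leq u\leq2$, homogeneity gives $\int_{\{F\leq u\}}w=u^{n/k}\Vol\{F\leq1\}$. Therefore $\rho_w(1)=\frac nk\Vol\{F\leq1\}>0$. By~\eqref{e:main},
$$\#\{x\in\Z^n:s<P(x)\leq s+h\}=h\big(\rho_w(1)+o(1)\big)s^{\frac nk-1}+\Delta_N(s+h)-\Delta_N(s).$$
If $P$ is irrational, Theorem~\ref{t:weighted}(2) gives the asymptotic formula of Theorem~\ref{t:gaps}. If $P$ is Diophantine, Theorem~\ref{t:weighted}(3) shows that the count is still positive for $h=s^{-\delta}$, with $\delta>0$ small and $s$ large. This proves Theorem~\ref{t:gaps}.

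Finally, suppose that $P$ is not irrational. Its values then lie in an arithmetic progression. So, for some fixed $h>0$, there are arbitrarily large $s$ for which the count above is zero. For these $s$, one of $|\Delta_N(s)|$ and $|\Delta_N(s+h)|$ is $\gtrsim s^{n/k-1}$. This completes the proof of Theorem~\ref{t:remainder}.\qed

\subsection{Indefinite forms}
By~\eqref{e:main} and Theorem~\ref{t:weighted}(2), the formula of Theorem~\ref{t:oppenheim} holds with $c_w=\rho_w(0)$. We only have to check that $\rho_w(0)>0$.

The real critical set of $F$ is an algebraic set of codimension at least $r(F)\geq2$, so its complement in $\R^n$ is connected. Since $F$ takes both signs on this complement, it has a zero $y_0$ with $\nabla F(y_0)\neq0$. By homogeneity, we may take $y_0$ so close to the origin that $w(y_0)>0$. Using $F$ as a local coordinate near $y_0$, we find $\int_{\{|F|\leq\varepsilon\}}w\gtrsim\varepsilon$ for all small $\varepsilon>0$. As $\rho_w$ is continuous, it follows that $\rho_w(0)>0$.\qed

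\end{document}
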